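\documentclass[oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\MinCol}{MinCol}
\DeclareMathOperator{\WCol}{WCol}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\VCSP}{VCSP}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Tp}{Tp}

\title[Switches and minimum-cost edge-coloring]{Switches and the complexity of\\ minimum-cost edge-coloring problems}
\author{Claude}
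\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the problem of finding a cheapest edge-coloring of an unweighted graph that avoids a fixed finite family of connected colored patterns. Every such problem is in P or NP-complete, and a linear program computed from the patterns and the costs tells which. If the patterns are cliques, the hard problems need time $2^{n^{2-o(1)}}$ under the Exponential Time Hypothesis. For weighted inputs the dichotomy holds over every relational signature. The proof combines Ramsey gadgets that fix colors up to local switches with covers on which a $p$-group acts.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a finite family of connected edge-colored graphs, and let $c$ assign a rational cost to each color. An edge-coloring of a graph is \emph{$\F$-free} if no member of $\F$ maps to it by a color-preserving homomorphism. We study the problem $\MinCol(\F,c)$:
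\begin{center}
\parbox{0.85\textwidth}{\it Given a simple graph and a number $t$, does the graph have an $\F$-free edge-coloring in which the costs of the edges add up to at most $t$?}
\end{center}
For $c=0$ this is the decision problem $\Col(\F)$. Barsukov, Mottet and Perinti~\cite{BMP} classified it for certain families of cliques and odd cycles. Barsukov, Feller, Hadek and Perinti~\cite{BFHP} then proved that $\Col(\F)$ is in P or NP-complete whenever $\F$ consists of cliques, for which homomorphic and induced copies are the same. We extend their theorem to optimization.

\begin{theorem}\label{thm:graphs}
Every problem $\MinCol(\F,c)$ is in P or NP-complete, and an algorithm, given $\F$ and $c$, names an alternative that holds. In the hard case there is $\varepsilon>0$ such that it is NP-hard to distinguish graphs $(V,E)$ of minimum cost at most $t$ from those of minimum cost above $t+\varepsilon|E|$.
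\end{theorem}

Exhaustive search takes time $2^{O(n^2)}$ on graphs with $n$ vertices. For cliques this exponent is optimal for every hard problem, including the hard decision problems of~\cite{BFHP}.

\begin{theorem}\label{thm:eth}
Assume the Exponential Time Hypothesis, and let $\F$ consist of cliques. If $\MinCol(\F,c)$ can be solved in time $2^{O(n^{2-\varepsilon})}$ for some $\varepsilon>0$, then it is in P.
\end{theorem}

We work with a more general problem $\WCol(\F,c)$, in which one colors the tuples of a relational structure and each tuple has a weight that multiplies its cost. Zero costs give the coloring problems behind the logic GMSNP, whose classification was asked for in~\cite{BCLW}. The colors ``keep'' and ``delete'' give the resilience problems of database theory in bag semantics. Dichotomies for those were proved for incidence-acyclic queries~\cite{BSL} and for digraph queries~\cite{BS}. Here hard constraints and costs may be combined freely.

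\subsection{A finite criterion}

The problem $\WCol(\F,c)$ reduces to the valued constraint satisfaction problem of a finite structure $\B$, whose elements describe how a few vertices can sit in an $\F$-free coloring. This is a version of the type reductions of~\cite{BM,BSL}. We show that it never turns an easy problem into a hard one. Let $p$ be the least prime larger than the domain of $\B$. The remaining notions are defined in Section~\ref{sec:prelim}. The \emph{simple} problems include those on graphs, oriented graphs and uniform hypergraphs.

\begin{theorem}\label{thm:main}
Let $\F$ be a finite family of connected colored relational structures.
\begin{enumerate}
\item If $\B$ has a cyclic fractional polymorphism of arity $p$, then $\WCol(\F,c)$ is in P.
\item Otherwise $\WCol(\F,c)$ is NP-complete.
\item In the second case, a simple problem stays NP-hard when all weights are $1$, even with an additive gap of $\varepsilon$ times the number of tuples, for some $\varepsilon>0$.
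\end{enumerate}
\end{theorem}

The structure $\B$ is computable and the condition in (1) is a linear program, so Theorem~\ref{thm:graphs} follows.

\subsection{Gadgets, switches and covers}

Our gadgets are modeled on those of~\cite{BFHP}: a Ramsey structure is joined to its ports by cylinders, which play the role of cut-homotopies. For general patterns all gadgets may have to share a few vertices, and a Ramsey argument does not control the colors around prescribed vertices. We show that these colors can still be fixed up to \emph{switches}, which generalize the exchange of two colors around a vertex.

Costs cause a second difficulty. Every two-coloring of a large clique has a monochromatic triangle, but only about a quarter of the triangles need be monochromatic. So the regular part found by Ramsey's theorem can be much more expensive than the average. To compare optima we use covers whose symmetries form a $p$-group, and symmetrize an optimal coloring with a cyclic operation.

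\subsection{Outlook}

Part (3) needs some hypothesis, since there is a resilience problem that is NP-hard with weights and in P without them~\cite{MG}. We do not determine the optimal exponent of the running time for patterns other than cliques.

\subsection{Overview}

Section~\ref{sec:prelim} introduces types and an algebraic condition (S). Section~\ref{sec:switch} treats switches. Section~\ref{sec:red} proves all hardness statements when (S) fails, using an algebraic result from Section~\ref{sec:local}. Section~\ref{sec:easy} shows that (S) implies the condition in Theorem~\ref{thm:main}(1). Two combinatorial constructions are deferred to Section~\ref{sec:tools}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Structures and types}

Fix a finite signature with arities between $1$ and $k$. A \emph{structure} is a finite set of vertices with a set of \emph{facts} $R(v_1,\dots,v_r)$. A symbol may be declared symmetric, and then the order of the entries is ignored. Every symbol has a finite set of colors, and a \emph{colored structure} gives each fact one color. The members of $\F$, called \emph{patterns}, are connected colored structures. We discard the trivial case of a pattern without facts. Let $\ell\ge k$ bound the number of vertices of a pattern.

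An \emph{input} $G$ is a structure with nonnegative rational weights on its facts. A coloring costs the sum, over all facts, of the weight times the cost of the color. Let $\opt(G)$ be the least cost of an $\F$-free coloring, or $\infty$ if there is none. The problem $\WCol(\F,c)$ asks whether $\opt(G)\le t$. It is \emph{simple} if in every $\F$-free structure each fact has $k$ distinct vertices and no two facts have the same vertex set. For graphs, take one symmetric binary symbol and add all loops to $\F$.

A \emph{query} on a finite set $V$ is a connected colored structure $Q$ on a subset of $[\ell]$, with a nonempty partial map from $Q$ to $V$. It \emph{holds} in a colored structure $Z\supseteq V$ if this map extends to a homomorphism $Q\to Z$. The \emph{type} $\tp_Z(V)$ is the set of queries that hold. It determines the colored facts on $V$. Recording pieces of patterns in this way goes back to~\cite{CSS,HN}.

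Let $\Tp(V)$ be the set of types of $V$ in $\F$-free structures. It is finite. It is also computable, since a type is unchanged if we keep only one witness for each query. For $U\subseteq V$, the restriction map $\Tp(V)\to\Tp(U)$ is onto, as one sees by adding isolated vertices.

\subsection{Complexes}

Fix $N$. A \emph{semi-complex} $J$ consists of finite sets $J_T$, for $\emptyset\ne T\subseteq[N]$, and compatible face maps $J_T\to J_{T'}$ for $T'\subseteq T$. Elements of $J_T$ are \emph{cells of sort $T$}. Those of sort $\{i\}$ are \emph{vertices of class $i$}, and those of sort $[N]$ are \emph{top cells}. Maps of semi-complexes preserve sorts and faces. In a \emph{complex}, cells are determined by their vertices. We then treat cells as vertex sets and also count the empty set as a cell.

The sets $\Tp(T)$ form a semi-complex, and a map into it is a \emph{typing}. A typed complex is \emph{realizable} if some $\F$-free structure contains its vertices and gives every cell its prescribed type. Here a cell is identified with its sort.

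\begin{lemma}\label{lem:real}
\begin{enumerate}[label=(\alph*)]
\item If two $\F$-free structures give the same type to their intersection, then their union is $\F$-free and leaves the types in both unchanged. Hence gluing realizable complexes along a cell preserves realizability.
\item A typed complex $P$ is realizable if each induced subcomplex on at most $\ell$ vertices has a type-preserving map to a realizable complex.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider colored structures $Z_i$ that pairwise intersect only inside a set $V$. Let $h$ map a connected $Q$ with at most $\ell$ vertices homomorphically to their union. If $h(Q)$ misses $V$, it lies in one $Z_i$. Otherwise assign each fact of $Q$ to some $Z_i$ containing its image, and split the facts assigned to each $Z_i$ into connected components. Distinct components meet only in $h^{-1}(V)$, and every component meets this set. So each component is a query that holds in its $Z_i$, and the components can be rerouted independently.

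For (a), let $V=Z_1\cap Z_2$ and reroute the components in $Z_2$ into $Z_1$. This gives a homomorphism $Q\to Z_1$ that agrees with $h$ on $h^{-1}(Z_1)$. The same works for $Z_2$, and both claims follow.

For (b), let $V$ be the vertex set of $P$. For each cell $\tau$ choose a structure $Z_\tau$ realizing its type, with private vertices outside $\tau$. Put $U=h(Q)\cap V$. The hypothesis gives a map from $U$ to an $\F$-free structure $Z'$ that preserves the types of the cells $\tau\cap U$. Rerouting extends it to a homomorphism $Q\to Z'$. So $Q$ is not a pattern, and a query on a cell that holds in $\bigcup Z_\tau$ already belongs to its prescribed type.
\end{proof}

\subsection{Valued CSPs}

A \emph{valued structure} is a finite domain with finitely many cost functions, taking values in $\mathbb Q\cup\{\infty\}$. An instance $J$ of its VCSP is a sum of cost functions applied to variables, with nonnegative rational weights, where $0\cdot\infty=\infty$. A \emph{solution} is an assignment of finite cost, and $\opt(J)$ is the least cost.

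An operation is \emph{cyclic} if it is invariant under cyclic shifts of its arguments. A \emph{cyclic fractional polymorphism} of arity $p$ is a random cyclic operation $g$ with
\[
\E f(g(x^1,\dots,x^p))\le \tfrac1p\bigl(f(x^1)+\dots+f(x^p)\bigr)
\]
for all cost functions $f$ and tuples $x^i$. The \emph{basic linear relaxation} minimizes the expected cost over probability distributions on the values of each variable and on the finite-cost tuples of each constraint, subject to consistent marginals.

\begin{theorem}[Kolmogorov, Krokhin and Rol\'inek~\cite{KKR}, with~\cite{Bul,Zhuk}]\label{thm:kkr}
If a valued structure has a cyclic fractional polymorphism of arity at least two, its VCSP is in P. Moreover, restrict each variable of a solvable instance $J$ to the values it takes in solutions. Then the basic linear relaxation has value $\opt(J)$.
\end{theorem}

The domain of $\B$ is the disjoint union of $\Tp([1]),\dots,\Tp([\ell])$. For each increasing injection $[i]\to[j]$, a binary cost function is $0$ on the graph of the corresponding restriction map and $\infty$ elsewhere. For each fact $\varphi$ with vertices in $[j]$, a unary cost function gives the cost of the color of $\varphi$ on those members of $\Tp([j])$ that contain $\varphi$, and is $\infty$ elsewhere.

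To reduce $\WCol(\F,c)$ to $\VCSP(\B)$, order the vertices of the input and take a variable for each nonempty set of at most $\ell$ vertices. Impose all restriction constraints, and add a weighted unary constraint for each fact. An $\F$-free coloring gives a solution of the same cost. The converse holds because the image of a pattern has at most $\ell$ vertices. This proves Theorem~\ref{thm:main}(1).

\subsection{Polymorphisms and condition (S)}

For an input $G\supseteq[N]$ with $\opt(G)<\infty$, we call the set
\[
\{\tp_Z([N]) : Z\text{ is $\F$-free and contains an optimal coloring of }G\}
\]
\emph{definable}. The structure $Z$ may have further vertices and facts. Let $\A_N$ have domain $\Tp([N])$, all definable sets as unary relations, and the equivalence relations $\sim_T$, ``equal after restriction to $T$'', for $T\subseteq[N]$. Its \emph{polymorphisms} are the operations that preserve these relations. For operations $f,g$ we write $f\sim_T g$ if $f(x)\sim_T g(x)$ for all $x$. An operation is \emph{Siggers} if $s(x,y,z,x)=s(y,x,y,z)$.

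\begin{itemize}
\item[(S)] For every $N$, some polymorphism of $\A_N$ induces a Siggers operation on $\Tp(T)$ for all $T\subseteq[N]$ with $|T|\le k$.
\end{itemize}

The \emph{minor} of an $n$-ary operation $f$ along $\pi\colon[n]\to[m]$ is $f^\pi(x)=f(x\circ\pi)$. A \emph{naked set} of an algebra is a subalgebra with a homomorphism onto a two-element algebra whose operations are projections.

\begin{theorem}\label{thm:alg}
\begin{enumerate}[label=(\alph*)]
\item A finite idempotent algebra without a Siggers term has a naked set~\cite{BJ,Sig,KMM}.
\item A finite algebra with a Siggers term has cyclic terms of all prime arities larger than its size~\cite{BK}.
\item If an idempotent clone has a minor-preserving map to the projections, then it has a clone homomorphism to the projections~\cite{Tay}.
\end{enumerate}
\end{theorem}

Part (b) is usually stated for idempotent algebras. The general case follows by restricting to a minimal image of a unary term.

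\section{Cylinders and switches}\label{sec:switch}

Fix $N$, and let $\A$ be the core of $\A_N$, that is, a retract all of whose endomorphisms are automorphisms. Let $A$ be its domain and $A_T=A/{\sim_T}\subseteq\Tp(T)$. An \emph{$A^n$-labeling} of a complex is a map to the semi-complex with cell sets $A_T^n$. A labeled complex is \emph{good} if each of its $n$ coordinates is realizable. A \emph{solution} of it is an $A$-labeling $s$ such that, for each top cell $\tau$ with label $(x_1,\dots,x_n)$, the value $s(\tau)$ lies in all definable sets containing $x_1,\dots,x_n$.

A complex is a \emph{cone over} a cell $\rho$ if $\tau\cup\rho$ is a cell for every cell $\tau$. A \emph{copy} of a labeled cone is an injective label-preserving map that fixes $\rho$. Given a coloring of cells, a copy is \emph{canonical} if the color of each of its cells containing $\rho$ depends only on the label. The following is proved in Section~\ref{sec:tools}.

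\begin{proposition}\label{prop:ramsey}
For every good cone $Y$ over $\rho$ and every $q$ there is a good cone $X$ over $\rho$, using only labels of $Y$, such that every $q$-coloring of the cells of $X$ has a canonical copy of $Y$.
\end{proposition}

We call $X$ a \emph{$q$-host} for $Y$.

Let $y,y'$ be two copies of a cone $Y$ in a labeled complex $Q$. To attach a \emph{cylinder} between them, add new vertices $(v,t)$ for $v\in Y\setminus\rho$ and $1\le t\le\ell+1$, and put $(v,0)=y(v)$ and $(v,\ell+2)=y'(v)$. For each cell of $Y$, and each way of placing its vertices outside $\rho$ within two consecutive levels, add a cell with the same label. Raising one class at a time gives copies
\begin{equation}\label{eq:cyl}
y=y_0,\ y_1,\ \dots,\ y_d=y',\qquad d=(\ell+2)(N-|\rho|).
\end{equation}
Consecutive copies differ on a single class, which does not occur in $\rho$.

An extension $Q^+$ of an $A$-labeled complex $Q$ is \emph{safe} if $Q'\cup Q^+$ is realizable for every realizable $Q'\supseteq Q$ that avoids the new vertices. A succession of safe extensions is safe. Gluing on a realizable complex along a cell is safe by Lemma~\ref{lem:real}(a). Attaching a cylinder is safe by Lemma~\ref{lem:real}(b): any $\ell$ vertices miss one of the new levels, and the levels below and above it fold onto $y$ and $y'$.

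\begin{definition}
A \emph{switch} at a cell $\rho$ of sort $R$ is an automorphism $\gamma$ of $\A$ with $\gamma\sim_T\mathrm{id}$ for all $T\not\supseteq R$. It acts on an $A$-labeling by applying $\gamma$ to the labels of the cells containing $\rho$.
\end{definition}

Switches are invertible and turn solutions into solutions.

\begin{proposition}\label{prop:pin}
Let $\rho$ be a cell of a realizable $A$-labeled complex $Q$. There is a safe extension $Q^+$, with labeling $\lambda$, that has the following property. If a solution $s$ of $Q^+$ agrees with $\lambda$ on all cells not containing $\rho$, then $s|_Q$ is obtained from $\lambda|_Q$ by switches at cells containing $\rho$.
\end{proposition}

For $\rho=\emptyset$ the conclusion applies to every solution.

\begin{proof}
We use downward induction on $|\rho|$. Let $R$ be the sort of $\rho$ and let $d$ be as in~\eqref{eq:cyl}. For a top cell $\rho$ we have $d=0$, and the induction hypothesis is not used.

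Form $Q_0$ by gluing to $Q$, along $\rho$, a top cell labeled $a$ for every $a\in A$ in the class $\lambda(\rho)$. For $t<d$, form $Q_{t+1}$ by adding to $Q_t$ the extensions given by induction for all its cells $\rho\cup\{v\}$ with $v\notin\rho$, using disjoint sets of new vertices. Let $Y_t$ be the largest cone over $\rho$ in $Q_t$. Glue an $|A|$-host $X$ for $Y_d$ to $Q_d$ along $\rho$, and attach a cylinder from every copy of $Y_d$ in $X$ to $Y_d$ itself. The result is a safe extension $Q^+$.

Let $s$ be as in the statement, and choose a copy $y_0$ of $Y_d$ in $X$ that is canonical for $s$. For $a$ in the class $\lambda(\rho)$, let $\gamma(a)$ be the value of $s$ on the top cells labeled $a$ in this copy. Put $\gamma(a)=a$ for all other $a$. Then $\gamma$ preserves the definable sets. It preserves $\sim_T$ for $T\supseteq R$ by canonicity, and $\gamma\sim_T\mathrm{id}$ for $T\not\supseteq R$ by the assumption on $s$. Since $\A$ is a core, $\gamma$ is a switch at $\rho$.

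Follow the cylinder that starts at $y_0$ and put $s_t=s\circ y_t$. We claim that, on $Y_{d-t}$, the solution $s_t$ is obtained from $\lambda$ by switches at cells containing $\rho$. For $t=0$ the switch is $\gamma$.

Given the claim for $t$, undo its switches in $s_{t+1}$ and call the result $s'$. Let $j$ be the class on which $y_t$ and $y_{t+1}$ differ. On $Y_{d-t}$, the solution $s'$ differs from $\lambda$ only at cells that contain $\rho$ and a vertex of class $j$. For a vertex $v\in Y_{d-t-1}$ of class $j$, define $s^v$ on $Q_{d-t}$ to be $s'$ at cells containing $\rho\cup\{v\}$ and $\lambda$ elsewhere. By the previous sentence this is compatible with faces, so it is a solution. By induction, its restriction to $Q_{d-t-1}$ arises from $\lambda$ by switches at cells containing $\rho\cup\{v\}$. Different $v$ affect disjoint sets of cells. Together these switches therefore produce $s'$ on $Y_{d-t-1}$, which proves the claim for $t+1$.

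For $t=d$ we obtain the assertion on $Y_0$. The other cells of $Q$ do not contain $\rho$, so $s$ equals $\lambda$ there and the switches have no effect.
\end{proof}

\section{Reductions}\label{sec:red}

In this section (S) fails for $N$, and $\A$ is the core of $\A_N$. A \emph{formula} is a set of clauses, each consisting of three distinct variables. An assignment satisfies a clause if exactly one of its variables is true. Satisfiability of formulas is NP-complete.

\subsection{The gadget}

For $I\subseteq[N]$ and a class $L$ of $\sim_I$ in $A$, put
\[
L^{[n]}=\{x\in L^n: x_1\sim_T\dots\sim_T x_n\text{ for all }T\not\supseteq I\}.
\]
A \emph{local operation} is a map $g\colon L^{[n]}\to A$ that preserves the definable sets and the relations $\sim_T$ with $T\supseteq I$, and satisfies $g(x)\sim_T x_1$ for $T\not\supseteq I$. The next statement is proved in Section~\ref{sec:local}.

\begin{proposition}\label{prop:local}
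One can choose $I$ with $|I|<k$, a class $L$, and a number $\beta(g)\in[n]$ for each $n$-ary local operation $g$, so that:
\begin{enumerate}[label=(\roman*)]
\item $\beta(g^\pi)=\pi(\beta(g))$;
\item $\beta(g)=\beta(g')$ if $g\sim_{[N]\setminus\{j\}}g'$ for some $j\notin I$;
\item $\beta(g)=\beta(g')$ if $g,g'$ are binary and $g'(x)=\delta_x(g(x))$, where the $\delta_x$ are automorphisms of $\A$ such that $x\sim_T x'$ implies $\delta_x\sim_T\delta_{x'}$ for all $T\supseteq I$.
\end{enumerate}
\end{proposition}

A \emph{gadget} is an input $G_*$ with disjoint vertex sets $\sigma,P_1,P_2,P_3$, where the \emph{ports} $P_i$ are copies of one set. For a formula $\Phi$, the input $G_\Phi$ has a copy of $G_*$ for each clause. We identify all copies of $\sigma$, identify the ports that belong to the same variable, and add the weights of coinciding facts.

\begin{theorem}\label{thm:gadget}
There is a gadget with $|\sigma|<k$ such that a formula $\Phi$ is satisfiable if and only if $G_\Phi$ has an $\F$-free coloring that is optimal on every copy of $G_*$.
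\end{theorem}

Thus a formula with $m$ clauses is satisfiable if and only if $\opt(G_\Phi)\le m\opt(G_*)$, and $\WCol(\F,c)$ is NP-hard.

\begin{proof}
Let $\sigma$ be a cell of sort $I$. Let $E_n$ consist of one top cell for each label in $L^{[n]}$, glued along $\sigma$. This is a good cone. Put $d=(\ell+2)(N-|I|)$ and let $Y$ be a $q$-host for $E_2$, where $q=|A|^{2d+2}\cdot|A|!$. Define $\pi_i\colon[3]\to[2]$ by $\pi_i(i)=1$ and $\pi_i(j)=2$ for $j\ne i$. Let $Y^i$ be $Y$ with each label $x$ replaced by $x\circ\pi_i$. Let $X$ be an $|A|$-host for the cone obtained by gluing $E_3,Y^1,Y^2,Y^3$ along $\sigma$.

Glue new copies of $Y^1,Y^2,Y^3$ to $X$ along $\sigma$. Their vertices outside $\sigma$ are the ports. Attach a cylinder from each copy of $Y^i$ in $X$ to the new $Y^i$, and call the result $K$. The cells of $K$ that do not contain $\sigma$ have constant tuples as labels, so they form a realizable $A$-labeled complex $K^0$. Attach to $K$ the extension of $K^0$ given by Proposition~\ref{prop:pin} with $\rho=\emptyset$. If $\sigma=\emptyset$, omit this step.

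Finally, for each top cell and each definable set containing the entries of its label, attach along that cell a private copy of an input defining the set. The union of these \emph{defining inputs}, with weights added, is $G_*$.

Suppose that $\Phi$ is satisfied. In the complex of a clause whose $j$th variable is true, keep the $j$th coordinate of all labels. A port then carries the first coordinate of $Y$ if its variable is true, and the second otherwise. So the labelings fit together. The whole complex arises from realizable cones glued along $\sigma$ by safe extensions, so some $\F$-free structure realizes it. The type of each top cell lies in all definable sets attached to it. By Lemma~\ref{lem:real}(a) we can add optimal colorings of all defining inputs, one at a time. This gives the required coloring. The case of one clause also shows that an optimal coloring of $G_*$ is optimal on each of its defining inputs.

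Conversely, take a coloring as in the statement. Its types, followed by the retraction onto $\A$, form a solution $s$ of the whole complex. For each clause $C$, Proposition~\ref{prop:pin} gives switches that turn $s$ into a solution $s_C$ of that clause's copy of $K$ which agrees with the labels on $K^0$. Choose in $X$ a canonical copy of $E_3\cup Y^1\cup Y^2\cup Y^3$. On its top cells, $s_C$ is given by a ternary local operation $f_C$. Declare the $i$th variable of $C$ true if $\beta(f_C)=i$, or equivalently if $\beta(f_C^{\pi_i})=1$. It remains to show that this is consistent.

Let the $i$th variable of $C$ be the $i'$th variable of $C'$. Follow the two cylinders from the chosen canonical copies to the common port. Along them, $s_C$ and $s_{C'}$ give $2d+2$ solutions of $Y$. On the port, a sequence of switches turns $s_C$ into $s_{C'}$. It acts at each cell of sort $T$ by a permutation of $A_T$, compatibly with faces. Color each cell of $Y$ by its $2d+2$ values and this permutation, and choose a canonical copy of $E_2$.

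We obtain binary local operations $g_0,\dots,g_d$ and $g_0',\dots,g_d'$, with $g_0=f_C^{\pi_i}$ and $g_0'=f_{C'}^{\pi_{i'}}$. Consecutive operations in either sequence satisfy the hypothesis of (ii), and $g_d,g_d'$ satisfy that of (iii). Hence $\beta(g_0)=\beta(g_0')$.
\end{proof}

\subsection{Removing the weights}\label{sec:unit}

We use the PCP theorem in its near-linear form~\cite{Dinur}. After standard local replacements, it turns a 3-SAT instance of size $m_0$, in polynomial time, into a formula with $m\le m_0^{1+o(1)}$ clauses and boundedly many occurrences of each variable. Satisfiability is preserved. In the unsatisfiable case every assignment violates at least $\delta m$ clauses, for a constant $\delta>0$.

Weights will become densities. A \emph{box} in $[M]^k$ is a set $D_1\cap\dots\cap D_k$ in which membership in $D_i$ does not depend on the $i$th coordinate. For $f\colon[M]^k\to\mathbb R$, let $\|f\|$ be the maximum of $|\E f1_D|$ over all boxes $D$. By convexity, the maximum is unchanged if each $1_{D_i}$ may be any $[0,1]$-valued function of the same coordinates.

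\begin{lemma}\label{lem:model}
Given $\varepsilon>0$, $q$, and finitely many numbers $\theta\in(0,1]$, there are $M$ and sets $H_\theta\subseteq[M]^k$ with the following property. If $f_1,\dots,f_q$ are the indicators of a partition of $H_\theta$, then there are functions $W_a\ge0$ on $[M]^k$ with $\sum_aW_a=1$ and $\|f_a-\theta W_a\|\le\varepsilon$.
\end{lemma}

\begin{proof}
This is the weak regularity argument of~\cite{FK}. Start with the trivial partition $\mathcal P$ of $[M]^k$. While some $\|f_a-\E(f_a\mid\mathcal P)\|$ exceeds $\varepsilon/2$, refine $\mathcal P$ by the sets $D_i$ of a witnessing box. This raises $\sum_a\E\,[\E(f_a\mid\mathcal P)^2]\le1$ by at least $\varepsilon^2/4$. So we stop with at most $b=b(\varepsilon,k)$ parts, all of them boxes.

On each part, let $W_a$ be the proportion of class $a$ among the points of $H_\theta$, choosing any distribution if there are none. Then $|\E(f_a\mid\mathcal P)-\theta W_a|\le|\E(1_{H_\theta}\mid\mathcal P)-\theta|$, and the right side has mean at most $b\|1_{H_\theta}-\theta\|$. There are at most $2^{kM^{k-1}}$ boxes. By Chernoff's bound, for large $M$ a random set of density $\theta$ satisfies $\|1_{H_\theta}-\theta\|\le\varepsilon/(2b)$.
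\end{proof}

\begin{proposition}\label{prop:unit}
If the problem is simple and \textup{(S)} fails, the conclusion of Theorem~\ref{thm:main}(3) holds.
\end{proposition}

\begin{proof}
Let $G=G_\Phi$ for a formula with $m$ clauses as above. Any two clauses are satisfiable together. So every fact of $G$ has $k$ distinct vertices, and distinct facts have distinct vertex sets. As $|\sigma|<k$, no fact lies inside $\sigma$. Each vertex outside $\sigma$ belongs to boundedly many gadgets. Hence the weights $w(\varphi)$ come from a fixed finite set, which we scale into $[0,1/2]$.

Fix a small $\eta>0$ and then a much smaller $\varepsilon>0$. Implicit constants below depend on neither. Apply Lemma~\ref{lem:model} to the densities $\theta_\varphi=w(\varphi)+\eta$, with $q$ the number of colors. The unweighted input $G'$ has $M$ copies of each vertex of $G$. Above each fact $\varphi$ it has the facts indexed by $H_{\theta_\varphi}$. Colorings of $G$ lift to $G'$, so for satisfiable $\Phi$,
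\begin{equation}\label{eq:yes}
M^{-k}\opt(G')\le m\opt(G_*)+O(\eta m).
\end{equation}

Now let $\Phi$ be unsatisfiable, and take any $\F$-free coloring of $G'$, of cost $tM^k$. Let $f_{\varphi,a}$ indicate the facts of color $a$ above $\varphi$, and take $W_{\varphi,a}$ from the lemma. Color $G$ at random: choose one copy of each vertex uniformly, and then give each $\varphi$ independently the color $a$ with the probability specified by $W_{\varphi,a}$. The expected cost is at most $t+O(\eta m)$.

Consider a homomorphism from an uncolored pattern to $G$. For it to preserve colors, boundedly many distinct facts $\varphi_i$ must receive prescribed colors $a_i$. Since the coloring of $G'$ is $\F$-free, $\E\prod_i f_{\varphi_i,a_i}=0$. Replace the factors by $\theta_{\varphi_i}W_{\varphi_i,a_i}$ one at a time. Each replacement changes the mean by at most $\varepsilon$, because every other factor omits a vertex of $\varphi_i$. All densities are at least $\eta$. So for small $\varepsilon$, the homomorphism preserves colors with probability at most $\eta^{\ell+1}$.

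The \emph{shape} of such a homomorphism $h$ consists of the pattern and the restriction of $h$ to $h^{-1}(\sigma)$. There are $O(1)$ shapes. The facts of a shape split into $r\le\ell$ \emph{pieces}, the classes connected through vertices outside $h^{-1}(\sigma)$. A homomorphism of that shape is an independent choice of a placement of each piece, and each piece has $O(m)$ placements.

Call a piece \emph{rare} if at most $\eta m$ of its placements preserve colors. Discard every clause whose gadget contains a fact used by such a placement of a rare piece. This discards $O(\eta m)$ clauses. If the remaining gadgets contain the image of a pattern, then none of its pieces is rare. So at least $(\eta m)^r$ of the $O(m^r)$ homomorphisms of its shape preserve colors. By Markov's inequality this has probability $O(\eta)$, and in that event we discard all clauses.

In expectation $O(\eta m)$ clauses are discarded, and the union of the remaining gadgets is $\F$-free. By Theorem~\ref{thm:gadget}, the optimally colored ones among them form a satisfiable subformula, so there are at most $(1-\delta)m$ of those. Every other remaining gadget exceeds the optimum by at least a constant $\zeta>0$, and a discarded gadget has bounded cost. Taking expectations,
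\[
t\ge m\opt(G_*)+\zeta\delta m-O(\eta m).
\]
For small $\eta$ this exceeds the bound~\eqref{eq:yes} by $\Omega(m)$, while $G'$ has $O(mM^k)$ facts.
\end{proof}

\subsection{Using few vertices}

For cliques we may take $\sigma=\emptyset$, by Lemma~\ref{lem:cliques} below. We then identify vertices without creating triangles, using Behrend's convexity argument~\cite{Beh} in the manner of Ruzsa and Szemer\'edi~\cite{RS}.

\begin{proposition}\label{prop:eth}
Let $\F$ consist of cliques, and suppose that Theorem~\ref{thm:gadget} holds with $\sigma=\emptyset$. For every $\varepsilon>0$, 3-SAT instances of size $m_0$ reduce in polynomial time to instances of $\MinCol(\F,c)$ with $O(m_0^{1/2+\varepsilon})$ vertices.
\end{proposition}

\begin{proof}
Start from a formula with $m$ clauses as in Section~\ref{sec:unit}. Fix a large $q$ and a large even $r$. Place the variables and clauses at distinct points of a grid $\{0,\dots,q-1\}^{rd}$ with $O(m)$ points, viewed as $r$ blocks of $d$ coordinates. Every permutation of the grid is a product of $2r-1$ permutations that each change only one block, and these can be found in polynomial time~\cite{Ben}. The incidences between variables and clauses split into boundedly many matchings. So we can join each variable to each of its clauses by a walk of $2r-1$ such steps, with every point visited $O(1)$ times.

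Put new copies of the variable along each walk, and use the last copy in the clause. Tie consecutive copies $x,x'$ by the clauses $(x,y,z)$ and $(x',y,z)$. Here $y,z$ are new variables, placed with both clauses at the point of $x$. The new formula still has a constant gap. Let $G'$ be the graph that Proposition~\ref{prop:unit} builds from it. It maps to $G_\Phi$, whose degree is bounded independently of $q$ and $r$. So $G'$ has a proper vertex coloring $i\colon G'\to[C]$, with $C$ independent of $q$ and $r$.

Give each vertex $v$ the point of its variable if it lies above a port, and of its clause otherwise. Split this point into halves $(a_v,b_v)$. Write $\approx$ for a difference of $\ell_1$-norm $O(d)$, with a constant depending only on $q$ and $C$. The points of adjacent vertices $u,v$ differ in at most one block, so $a_u\approx a_v$, $b_u\approx b_v$ and $\|b_u\|_2^2\approx\|b_v\|_2^2$. Call vertices \emph{alike} if they have the same value of
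\[
\bigl(i(v),\ a_v+i(v)b_v,\ \|b_v\|_2^2\bigr).
\]
Let $u,v,w$ be alike to $u',v',w'$ respectively, with colors $i_1,i_2,i_3$.

If $uv$ and $u'v'$ are edges, then $a_u+ib_u\approx a_{u'}+ib_{u'}$ for both $i=i_1$ and $i=i_2$. These colors differ, so all four points are $\approx$-close.

If $uv'$, $vw'$ and $wu'$ are edges, then the three colors are distinct and
\[
a_u+i_1b_u\approx a_w+i_1b_w,\qquad a_v+i_2b_v\approx a_u+i_2b_u,\qquad a_w+i_3b_w\approx a_v+i_3b_v.
\]
Adding gives $(i_1-i_2)b_u+(i_2-i_3)b_v+(i_3-i_1)b_w\approx0$. So one of the three vectors is $\approx\mu b+(1-\mu)b'$, where $b,b'$ are the other two and $1/C\le\mu\le1-1/C$. All coordinates are bounded by $q$, and the three squared norms are $\approx$-close. Hence
\[
\mu(1-\mu)\|b-b'\|_2^2=\mu\|b\|_2^2+(1-\mu)\|b'\|_2^2-\|\mu b+(1-\mu)b'\|_2^2=O(d).
\]
The vectors are integral, so $b\approx b'$. It follows that all six points are $\approx$-close.

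An $\ell_1$-ball of radius $O(d)$ in $\Z^{rd}$ has $r^{O(d)}$ points. We can therefore give the vertices $r^{O(d)}$ auxiliary colors, greedily, so that distinct vertices within the distances just obtained get different colors. Identify alike vertices of the same auxiliary color. The first case above shows that no two edges are merged, and the second shows that every triangle comes from a triangle. So every clique comes from a clique, and the $\F$-free colorings and their costs are unchanged. The new graph has at most $((C+1)q)^{rd/2}r^{O(d)}$ vertices. Choosing first $q$ and then $r$ large makes this $O(m^{1/2+\varepsilon/2})$.
\end{proof}

\section{Local operations choose a coordinate}\label{sec:local}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let the idempotent polymorphisms of $\A$ act on $\prod_{|T|\le k}A_T$. None of them is Siggers there, since precomposing it with the retraction would give (S) for $N$. So this algebra has a naked set. A naked set of a product of two idempotent algebras yields one in a factor: either its homomorphism factors through the first projection, or some fiber of that projection maps onto both elements. Thus some $A_S$ with $|S|\le k$ has a naked set. Let $D_0,D_1\subseteq A$ be the preimages of its two classes. Each idempotent polymorphism $f$ acts on $\{D_0,D_1\}$ as the projection to a coordinate $\alpha(f)$.

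\smallskip
\emph{The set $I$.} Let $I$ consist of those $i$ for which there are idempotent polymorphisms $f\sim_{[N]\setminus\{i\}}f'$ with $\alpha(f)\ne\alpha(f')$. Then $I\subseteq S$. There are binary idempotent polymorphisms $u,v$ with
\begin{equation}\label{eq:uv}
\alpha(u)=1,\qquad\alpha(v)=2,\qquad u\sim_Tv\ \text{ for all }T\not\supseteq I.
\end{equation}
Indeed, taking minors gives for each $i\in I$ a binary pair $u_i\sim_{[N]\setminus\{i\}}v_i$ with values $1$ and $2$ under $\alpha$. Start with the two projections, and for each $i$ in turn replace $(u,v)$ by $(u_i(u,v),v_i(u,v))$. Earlier agreements survive by idempotence.

Next, there are $a_0\in D_0$ and $a_1\in D_1$ with $a_0\sim_Ia_1$. Suppose not. Let $f(x,y)$ be $v(x,y)$ if the $\sim_I$-class of $x$ meets $D_0$, and $u(x,y)$ otherwise. This idempotent operation preserves the definable sets. It preserves $\sim_T$ for $T\supseteq I$ because related arguments fall under the same case, and for other $T$ by~\eqref{eq:uv}. But it maps both $D_0\times D_1$ and $D_1\times D_0$ into $D_1$, a contradiction. In particular $I\ne S$, so $|I|<k$. Let $L$ be the $\sim_I$-class of $a_0$ and $a_1$.

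\smallskip
\emph{Two representatives.} Read a word over $\{a_0,a_1\}$ as a map $A\to A$, by applying $z\mapsto u(z,a)$ for its letters $a$ from left to right. The maps given by nonempty words form a finite semigroup $\Sigma$. Let the word $e$ represent an idempotent in its minimal ideal. Then $e\Sigma e$ is a group, so there is $\omega\ge1$ such that $(ea_0e)^\omega$ and $(ea_1e)^\omega$ both act as $e$.

Spell $e$ with variables $y_0,y_1$ in place of $a_0,a_1$. Define $r_j(y_0,y_1,x_1,\dots,x_n)$ by applying the word
\[
(ex_1e)^\omega\cdots(ex_ne)^\omega
\]
to $y_0$, using $v$ instead of $u$ at the first occurrence of $x_j$. The $r_j$ are idempotent polymorphisms, $r_j$ acts on $\{D_0,D_1\}$ as $x_j$, and $r_1\sim_T\dots\sim_Tr_n$ for $T\not\supseteq I$. Now substitute $a_0,a_1$ for $y_0,y_1$ and $a_{i_1},\dots,a_{i_n}$ for the other variables. The part of the word before the first $x_j$ acts as $e$, and the blocks after the $j$th have no effect. Hence
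\begin{equation}\label{eq:rep}
r_j(a_0,a_1,a_{i_1},\dots,a_{i_n})=b_{i_j}
\end{equation}
for elements $b_0\in D_0\cap L$ and $b_1\in D_1\cap L$ that depend on neither $j$ nor $n$.

Let $g$ be an idempotent local operation. Put $F_g=g(r_1,\dots,r_n)$ at arguments where all $r_j$ lie in $L$, and $F_g=r_1$ elsewhere. Then $F_g$ is idempotent and preserves the definable sets. It preserves $\sim_T$ for $T\supseteq I$ as before, and $F_g\sim_Tr_1$ for other $T$. So it is a polymorphism. By~\eqref{eq:rep},
\[
F_g(a_0,a_1,a_{i_1},\dots,a_{i_n})=g(b_{i_1},\dots,b_{i_n}).
\]
Since $g$ is idempotent, $\alpha(F_g)$ is neither of the first two coordinates. So there is a unique $j=\beta_0(g)$ with $g(b_{i_1},\dots,b_{i_n})\in D_{i_j}$ for all $i_1,\dots,i_n$. This description shows that $\beta_0$ satisfies (i). It satisfies (ii) by the definition of $I$, applied to $F_g$ and $F_{g'}$.

\smallskip
\emph{The map $\beta$.} The idempotent local operations form a clone, on which the relations $\sim_{[N]\setminus\{j\}}$ for $j\notin I$ are congruences. The map $\beta_0$ factors through the quotient by their join. Theorem~\ref{thm:alg}(c), applied to this quotient, gives a clone homomorphism $\beta$ satisfying (ii).

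For an arbitrary local operation $g$, let $e_g$ be $a\mapsto g(a,\dots,a)$ on $L$ and the identity elsewhere. This is an endomorphism of $\A$, hence an automorphism, and $e_g^{-1}g$ is an idempotent local operation. Put $\beta(g)=\beta(e_g^{-1}g)$. Normalization commutes with minors and preserves $\sim_T$, so (i) and (ii) still hold.

For (iii), replace $\delta_x$ by $e_{g'}^{-1}\delta_xe_g$, so that we may assume $g,g'$ to be idempotent. Then $h(x_1,x_2,z)=\delta_{(x_1,x_2)}(z)$ is an idempotent local operation. Indeed, for $T\not\supseteq I$ we have $z\sim_Tg(x)$, and so $\delta_x(z)\sim_Tg'(x)\sim_Tx_1$; the other conditions are immediate. The map $f\mapsto h(x_1,x_2,f(x_1,x_2))$ is injective on the finite set of binary idempotent local operations. It is therefore onto, so $\beta$ is not constant on its image. This forces $\beta(h)=3$. As the map sends $g$ to $g'$, we get $\beta(g)=\beta(g')$.
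\end{proof}

If $\F$ consists of cliques, we may instead define the type of a vertex set to be the colored graph it induces. These types are finite in number, record the colored facts, have surjective restriction maps and satisfy Lemma~\ref{lem:real}. Our proofs use nothing else about types.

\begin{lemma}\label{lem:cliques}
With these types, the set $I$ above is empty.
\end{lemma}

\begin{proof}
A single vertex has only one type, so $|S|=2$. Suppose that $S=\{1,2\}$ and $I=\{1\}$. Extend $\alpha$ to all polymorphisms of $\A_N$ by restricting to $A$, retracting, and composing with the inverse of the unary minor. The value depends only on the operation induced on $\Tp(S)$, and it is invariant under $\sim_{[N]\setminus\{2\}}$. Extend $u,v$ to $\A_N$ through the retraction, and conjugate them by the transposition of the classes $1$ and $2$. This gives polymorphisms $u'\sim_{[N]\setminus\{2\}}v'$. Edges are undirected, so the transposition fixes every member of $\Tp(S)$. Thus $1=\alpha(u')=\alpha(v')=2$, a contradiction.
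\end{proof}

\section{Symmetric optima}\label{sec:easy}

\begin{theorem}\label{thm:easy}
If \textup{(S)} holds, then $\B$ has a cyclic fractional polymorphism of arity $p$.
\end{theorem}

\subsection{Proofs of the main theorems}

If $\B$ has no such fractional polymorphism, then (S) fails. Theorem~\ref{thm:gadget} and Proposition~\ref{prop:unit} then give parts (2) and (3) of Theorem~\ref{thm:main}; membership in NP is clear.

For Theorem~\ref{thm:eth}, use the types of Lemma~\ref{lem:cliques}. If (S) holds, the problem is in P. Otherwise Proposition~\ref{prop:eth} applies, and an algorithm with running time $2^{O(n^{2-\varepsilon})}$ would solve 3-SAT instances of size $m_0$ in time $2^{o(m_0)}$. This contradicts the Exponential Time Hypothesis~\cite{IPZ}. \qed

\subsection{Proof of Theorem~\ref{thm:easy}}

Assume (S). Say that a valued structure has \emph{symmetric optima} if every solvable instance with an action of $\Z_p$ by automorphisms has an invariant optimal solution. The following is a standard duality argument.

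\begin{lemma}\label{lem:farkas}
A valued structure with symmetric optima has a cyclic fractional polymorphism of arity $p$.
\end{lemma}

\begin{proof}
Take the $p$-tuples over the domain as variables, so that assignments are $p$-ary operations $g$. For each cost function $f$ and finite-cost tuples $x^1,\dots,x^p$, include the constraint with value $f(g(x^1,\dots,x^p))$. Cyclic shifts act on this instance, and the invariant solutions are cyclic operations. Suppose that no distribution on them is a fractional polymorphism. By the minimax theorem, there are weights on the constraints for which every invariant solution costs more than the average of the $p$ projections. Averaging the weights over the shifts changes neither cost. For the averaged weights no invariant solution is optimal, a contradiction.
\end{proof}

\begin{lemma}\label{lem:invariant}
Let $G$ be an input with linearly ordered vertices and $\opt(G)<\infty$. Let a finite $p$-group $\Lambda$ act on $G$ by automorphisms that preserve the order within each fact. Then $G$ has a $\Lambda$-invariant optimal coloring.
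\end{lemma}

\begin{proof}
Let $B$ be the disjoint union of $\Tp([1]),\dots,\Tp([k])$. Call an operation $f$ on $B$ \emph{admissible} if it preserves each $\Tp([j])$ and has the following property for every ordered input $H$. Whenever $\F$-free structures $Z_1,\dots,Z_n$ contain optimal colorings of $H$, there is another such structure $Z$ with
\[
\tp_Z(U)=f(\tp_{Z_1}(U),\dots,\tp_{Z_n}(U))
\]
for all nonempty sets $U$ of at most $k$ vertices of $H$. Here $U$ is identified with $[|U|]$ by the order. The admissible operations form a clone.

By (S) and Ramsey's theorem, for each $m$ some polymorphism of some $\A_N$ has the following property. On the subsets of size at most $k$ of some $m$-set, it induces Siggers operations that depend only on the size. One list of these operations occurs for arbitrarily large $m$. Combine it into a Siggers operation on $B$ that is constant on arguments of mixed sizes. This operation is admissible: place $H$ on such an $m$-set, add the rest of $[N]$ as isolated vertices, and use that the polymorphism preserves the set defined by $H$. By Theorem~\ref{thm:alg}(b), there is an admissible cyclic operation $f$ of arity $p$.

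Now induct on $|\Lambda|$. Take a normal subgroup $\Lambda'$ of index $p$, an element $g\notin\Lambda'$, and a $\Lambda'$-invariant optimal coloring $\chi$. The colorings $\chi,g\chi,\dots,g^{p-1}\chi$ are fixed by $\Lambda'$ and permuted cyclically by $g$. Applying $f$ to them gives a $\Lambda$-invariant optimal coloring.
\end{proof}

The next construction is carried out in Section~\ref{sec:tools}.

\begin{proposition}\label{prop:cover}
Let $\Z_p$ act on a semi-complex $J$. There are a complex $P$, a surjective map $P\to J$, and a finite $p$-group acting on $P$ whose orbits on cells are the preimages of the $\Z_p$-orbits. Moreover, every typing of $J$ lifts to a realizable typing of $P$.
\end{proposition}

Define $\B_N$ like $\B$, but with the sets $\Tp(T)$ for $T\subseteq[N]$ and $1\le|T|\le\ell$, and with inclusions in place of increasing injections.

\begin{lemma}\label{lem:partite}
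Every $\B_N$ has symmetric optima.
\end{lemma}

\begin{proof}
Take a solvable instance with a $\Z_p$-action, and ignore variables that occur in no constraint. Each variable takes its values in one $\Tp(T)$. Replace it by a cell of sort $T$ with all its faces, and identify faces as the binary constraints prescribe. This gives a semi-complex $J$ with a $\Z_p$-action. The solutions are the typings of $J$ that contain the facts required by the unary constraints.

Take $P$ from Proposition~\ref{prop:cover} and define an input $G$ on its vertices, ordered by class. For a unary constraint on a cell $e$, put its fact on every cell above $e$, dividing its weight equally among them. Every solution lifts to a realizable typing of $P$, which yields an $\F$-free coloring of $G$ of the same cost. Conversely, Lemma~\ref{lem:invariant} gives an invariant optimal coloring of $G$. The types of the cells in this coloring are constant on orbits. They therefore descend to an invariant solution of cost $\opt(G)$, and this solution is optimal.
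\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:easy}]
Let $J$ be an instance of $\VCSP(\B)$ in which the constraints confine each variable to one set $\Tp([j])$. Define an instance $J_N$ of $\VCSP(\B_N)$ as follows. For a variable $v$ with values in $\Tp([j])$ and an injection $\nu\colon[j]\to[N]$, take a variable $(v,\nu)$. Its values, the types on the image of $\nu$, are identified with $\Tp([j])$. A restriction constraint from $v$ to $w$ along $\iota$ gives one from each $(v,\nu)$ to $(w,\nu\iota)$. A unary constraint on $v$ is copied to all $(v,\nu)$, with its weight divided equally. Solutions of $J$ lift, so $\opt(J_N)\le\opt(J)$.

We claim that equality holds for large $N$. Let $s$ be an optimal solution of $J_N$. By Ramsey's theorem there is an $\ell$-set in $[N]$ such that, for increasing $\nu$ into this set, $s(v,\nu)$ has a value $s_0(v)$ independent of $\nu$. Then $s_0$ is a solution of $J$. Consider two points of the basic linear relaxation of $J_N$: the lift $\mu_0$ of $s_0$, and the average $\mu$ of the translates of $s$ under all permutations of $[N]$. The support of $\mu_0$ lies in that of $\mu$. So for small $\varepsilon>0$, the point $(1+\varepsilon)\mu-\varepsilon\mu_0$ is feasible and uses only values taken by solutions. By Lemmas~\ref{lem:farkas} and~\ref{lem:partite} and Theorem~\ref{thm:kkr}, it costs at least $\opt(J_N)$, which is the cost of $\mu$. Hence $s_0$ costs at most $\opt(J_N)$, proving the claim.

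Now let $\Z_p$ act on a solvable instance $J$, and form $\bar J$ by identifying the variables in each orbit. The solutions of $\bar J$ and $\bar J_N$ are the invariant solutions of $J$ and $J_N$. For large $N$, the claim and Lemma~\ref{lem:partite} give
\[
\opt(\bar J)=\opt(\bar J_N)=\opt(J_N)\le\opt(J).
\]
So $\B$ has symmetric optima, and Lemma~\ref{lem:farkas} applies.
\end{proof}

\section{Hosts and covers}\label{sec:tools}

The first proof adapts the partite construction of Ne\v set\v ril and R\"odl~\cite{NR}, iterated as by Hubi\v cka and Ne\v set\v ril~\cite{HN}.

\begin{proof}[Proof of Proposition~\ref{prop:ramsey}]
Keep only the cells containing $\rho$, and delete $\rho$ from them without changing their labels. This identifies cones with complexes on the remaining classes that map to a semi-complex of labels. Call such a complex good if its cone is good, and \emph{$j$-good} if every set of at most $j$ vertices induces a good complex. By Lemma~\ref{lem:real}, goodness is preserved by gluing along a cell and by passing to a complex that maps to a good one, and $\ell$-good complexes are good.

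\smallskip
\emph{One step.} Let a complex $P$ map to a semi-complex $K$, and let $e$ be a cell in the image. Let $\Omega$ be the set of cells above $e$, and let $Q$ be induced by the vertices above the vertices of $e$. By the Hales--Jewett theorem, choose $n$ so that every $q$-coloring of $\Omega^n$ has a monochromatic combinatorial line. A line sends each vertex $v\in Q$ to a word of length $n$. The word has $v$ in the moving coordinates, and in each fixed coordinate it has that cell's vertex of the same class as $v$. Form $P'$ by taking a copy of $P$ for each line and replacing its vertices in $Q$ by these words. The words form the \emph{base}, and all other vertices are private to their copy.

Suppose that a cell of one copy has all its vertices in a second copy. Then it lies in the base and comes from a cell $\tau'$ of $Q$. Each of its coordinates is $\tau'$ or a face of a member of $\Omega$. Reading a moving coordinate of the second line shows that it also comes from a cell $\tau$ of the second copy. By symmetry, either $\tau=\tau'$ or both lie above the same face of $e$. So the copies are induced and $P'$ maps to $K$. Every word in $\Omega^n$ gives a cell of $P'$. Hence every $q$-coloring of $P'$ has a copy of $P$ whose cells above $e$ have one color.

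Suppose also that $K$ is a $j$-good complex and $P$ is $(j+1)$-good, with the labels pulled back from $K$. We show that $P'$ is $(j+1)$-good. Let $U$ have at most $j+1$ vertices. If $U$ lies in one copy, it is good. If it lies in the base, it maps into $e$ and is good. Otherwise some copy has a private vertex in $U$. Let $U_1$ be the part of $U$ in that copy, and let $U_2$ be $U$ without the private vertices of that copy. Both are proper subsets, so their images induce good subcomplexes of $K$. Every cell in $U$ lies in $U_1$ or $U_2$, and $U_1\cap U_2$ maps onto a face of $e$. So $U$ maps to the complex obtained by gluing disjoint copies of these two subcomplexes along that face, and is good.

\smallskip
\emph{Iteration.} A \emph{round} starts with a complex $P_0$ and performs the step for every cell $e$ in its image. Going backwards through the steps, every $q$-coloring of the result has a copy of $P_0$ on which colors depend only on the image in $K$.

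Let $X_1$ result from a round with $P_0=Y$ and $K$ the semi-complex of labels. It is $1$-good and has the required coloring property. Let $X_{j+1}$ result from a round with $K=X_j$ and $P_0$ the disjoint union of all copies of $Y$ in $X_j$. Then $X_{j+1}$ is $(j+1)$-good. A coloring of $X_{j+1}$ induces, through a suitable copy of $P_0$, a coloring of $X_j$, with arbitrary colors outside the image. A canonical copy of $Y$ in $X_j$ lifts to that copy of $P_0$. So $X=X_\ell$ is as required.
\end{proof}

The second proof unwinds cycles and missing faces, as in the work of Hodkinson and Otto~\cite{HO} and of Hubi\v cka, Kone\v cn\'y and Ne\v set\v ril~\cite{HKN}. We use linear equations modulo $p$, so that the symmetries form a $p$-group.

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Let $V$ be the vertex set of $J$. A \emph{system} consists of a subgroup $\Pi\le(\Z_p^\ell)^V$ and, for each cell $e$, a coset $C_e$ of the restriction of $\Pi$ to the vertices of $e$. We require that $C_e$ restricts into $C_f$ for every face $f$ of $e$. A cell of $J^+$ is a cell $e$ of $J$ together with one element of $C_e$ for every system. Faces are given by restriction.

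The product of the groups $\Pi$ acts on $J^+$ by translations, transitively on the cells above each cell of $J$. Automorphisms of $J$ permute the systems, so they lift to $J^+$ and normalize the translations. Thus a $p$-group acting on $J$ yields, as a semidirect product, a $p$-group acting on $J^+$ whose orbits are the preimages of its orbits.

First, $J^+$ is a complex. Let $e\ne e'$ be cells of $J$ with the same vertex set $U$, and fix $z\ne0$ in $\Z_p^\ell$. Define $\Pi$ by $\sum_{u\in U}x_u=0$. Let $C_f$ be the restriction to $f$ of the coset $\sum_{u\in U}x_u=z$ if $e$ is a face of $f$, and of $\Pi$ otherwise. The two restrictions agree when $f$ misses a vertex of $U$, so this is a system. Since $C_e\cap C_{e'}=\emptyset$, cells above $e$ and $e'$ have different vertex sets.

Next let $J$ be a complex. A \emph{hole} is a set $U$ with $3\le|U|\le\ell$ that induces a cycle or the boundary of a simplex. We claim that no subcomplex of $J^+$ maps isomorphically onto a hole. A hole has $|U|$ maximal cells, its \emph{facets}, which we use to index coordinates of $\Z_p^\ell$. Call $x\in(\Z_p^\ell)^V$ a \emph{flow} if it vanishes outside $U$ and each $x_u$ is supported on the facets containing $u$, with coordinate sum zero. Put $\partial x=\sum_ux_u$, and let $\Pi$ consist of the flows with $\partial x=0$.

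Fix a facet $e_1$. For a cell $f$ of $J$, let $C_f$ consist of the restrictions to $f$ of the flows with $\partial x=1_{e_1}-1_{e'}$, where $e'$ is any facet other than $f\cap U$. If facets $e',e''$ share a vertex outside $f$, then a flow supported on that vertex has $\partial x=1_{e'}-1_{e''}$. In both kinds of holes, such steps connect all facets other than $f\cap U$. Hence $C_f$ is independent of $e'$. It is nonempty because the hole is connected, so we have a system. An isomorphic lift of the hole would give a flow with $(\partial x)_e=1$ for $e=e_1$ and $(\partial x)_e=0$ for all other facets $e$, since $(\partial x)_e$ depends only on the restriction of $x$ to $e$. But the coordinates of $\partial x$ sum to zero. This proves the claim.

Now put $J_0=J$ and $J_{j+1}=J_j^+$, and let $P=J_m$ with $m=\ell2^\ell+2$. Take at most $\ell$ vertices of $P$ and follow the subcomplexes induced by their images in $J_m,\dots,J_1$. Each step loses a vertex, or keeps the vertices and gains a cell, or is an isomorphism. By the choice of $m$, some step is an isomorphism. Its target has no hole, by the claim. So its graph is chordal and each of its cliques is a cell. A chordal graph has a vertex whose neighborhood is a clique, so this complex can be built by repeatedly gluing on a cell along a face. By Lemma~\ref{lem:real}(a), all its typings are realizable. Lemma~\ref{lem:real}(b) now shows that every typing of $P$ lifted from $J$ is realizable.
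\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BFHP} A.~Barsukov, R.~Feller, M.~Hadek, D.~Perinti, Cut-homotopies and the complexity of edge-coloring problems, arXiv:2607.09631.

\bibitem{BMP} A.~Barsukov, A.~Mottet, D.~Perinti, Edge-coloring problems with forbidden patterns and planted colors, arXiv:2507.19000.

\bibitem{BK} L.~Barto, M.~Kozik, Absorbing subalgebras, cyclic terms, and the constraint satisfaction problem, \emph{Log. Methods Comput. Sci.} 8 (2012).

\bibitem{Beh} F.~Behrend, On sets of integers which contain no three terms in arithmetical progression, \emph{Proc. Nat. Acad. Sci. USA} 32 (1946).

\bibitem{Ben} V.~Bene\v s, \emph{Mathematical Theory of Connecting Networks and Telephone Traffic}, Academic Press, 1965.

\bibitem{BCLW} M.~Bienvenu, B.~ten Cate, C.~Lutz, F.~Wolter, Ontology-based data access: a study through disjunctive Datalog, CSP, and MMSNP, \emph{ACM Trans. Database Syst.} 39 (2014).

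\bibitem{BM} M.~Bodirsky, A.~Mottet, A dichotomy for first-order reducts of unary structures, \emph{Log. Methods Comput. Sci.} 14 (2018).

\bibitem{BS} M.~Bodirsky, \v Z.~Semani\v sinov\'a, The complexity of resilience for digraph queries, arXiv:2601.05346.

\bibitem{BSL} M.~Bodirsky, \v Z.~Semani\v sinov\'a, C.~Lutz, The complexity of resilience problems via valued constraint satisfaction, arXiv:2309.15654.

\bibitem{Bul} A.~Bulatov, A dichotomy theorem for nonuniform CSPs, FOCS 2017.

\bibitem{BJ} A.~Bulatov, P.~Jeavons, Algebraic structures in combinatorial problems, Technical Report MATH-AL-4-2001, TU Dresden.

\bibitem{CSS} G.~Cherlin, S.~Shelah, N.~Shi, Universal graphs with forbidden subgraphs and algebraic closure, \emph{Adv. Appl. Math.} 22 (1999).

\bibitem{Dinur} I.~Dinur, The PCP theorem by gap amplification, \emph{J. ACM} 54 (2007).

\bibitem{FK} A.~Frieze, R.~Kannan, Quick approximation to matrices and applications, \emph{Combinatorica} 19 (1999).

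\bibitem{HO} I.~Hodkinson, M.~Otto, Finite conformal hypergraph covers and Gaifman cliques in finite structures, \emph{Bull. Symb. Log.} 9 (2003).

\bibitem{HKN} J.~Hubi\v cka, M.~Kone\v cn\'y, J.~Ne\v set\v ril, All those EPPA classes, \emph{Trans. Amer. Math. Soc.} 375 (2022).

\bibitem{HN} J.~Hubi\v cka, J.~Ne\v set\v ril, All those Ramsey classes, \emph{Adv. Math.} 356 (2019).

\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, F.~Zane, Which problems have strongly exponential complexity?, \emph{J. Comput. System Sci.} 63 (2001).

\bibitem{KMM} K.~Kearnes, P.~Markovi\'c, R.~McKenzie, Optimal strong Mal'cev conditions for omitting type 1 in locally finite varieties, \emph{Algebra Universalis} 72 (2014).

\bibitem{KKR} V.~Kolmogorov, A.~Krokhin, M.~Rol\'inek, The complexity of general-valued CSPs, \emph{SIAM J. Comput.} 46 (2017); arXiv:1502.07327.

\bibitem{MG} N.~Makhija, W.~Gatterbauer, A unified approach for resilience and causal responsibility with integer linear programming (ILP) and LP relaxations, \emph{Proc. ACM Manag. Data} 1 (2023).

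\bibitem{NR} J.~Ne\v set\v ril, V.~R\"odl, The partite construction and Ramsey set systems, \emph{Discrete Math.} 75 (1989).

\bibitem{RS} I.~Ruzsa, E.~Szemer\'edi, Triple systems with no six points carrying three triangles, \emph{Colloq. Math. Soc. J\'anos Bolyai} 18 (1978).

\bibitem{Sig} M.~Siggers, A strong Mal'cev condition for locally finite varieties omitting the unary type, \emph{Algebra Universalis} 64 (2010).

\bibitem{Tay} W.~Taylor, Varieties obeying homotopy laws, \emph{Canad. J. Math.} 29 (1977).

\bibitem{Zhuk} D.~Zhuk, A proof of the CSP dichotomy conjecture, \emph{J. ACM} 67 (2020).

\end{thebibliography}

\end{document}
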